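# Symmetry and asymptotics of singular solutions to the critical anisotropic $p$-Laplace equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study positive solutions of $-\Delta_p^Hu=u^{p^*-1}$ with a non-removable isolated singularity, where $\Delta_p^H$ is the $p$-Laplacian of a smooth, uniformly convex norm $H$. Nothing is assumed about the solution near the singular point. We prove that solutions in the punctured space are Wulff symmetric and of Fowler type, and that local solutions approach a Fowler solution at a power rate. This gives the theorem of Caffarelli, Gidas and Spruck for the critical exponent, for every $1<p<N$ and every such norm. Reflections are replaced by a scale-invariant monotonicity formula.

## 1. Introduction

Symmetry theorems for positive solutions of elliptic equations usually rest on reflections, through the moving plane method of Alexandrov [A], Serrin [S2] and Gidas, Ni and Nirenberg [GNN]. One strength of the method is that it tolerates singularities of unknown size. Sciunzi [Sc] exploited this for singular sets of zero capacity. Biagi, Esposito, Montoro and Vecchi [BEMV] then reached cooperative $p$-Laplacian systems with a first order term, with no growth condition near the singular set.

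The model result on singular solutions is due to Caffarelli, Gidas and Spruck [CGS], and was refined in [KMPS]. It says that singular solutions of $-\Delta u=u^{(N+2)/(N-2)}$ in the punctured space are radial, and that they describe every isolated singularity. The case $p\neq2$ is very recent. Esposito, Muglia, Sciunzi and Vuono [EMSV] treated subcritical powers by moving planes, and Yang [Y] treated the critical power using Steiner symmetrization.

These proofs need the operator to be invariant under reflections. That invariance is lost when the Euclidean norm of the gradient is replaced by a general norm. For *regular* solutions there are substitutes. The isoperimetric method of Lions [L] was adapted in [BFK, DPV]. Entire solutions of the critical equation were classified by Ciraolo, Figalli and Roncoroni [CFR] under finite energy, and by Le [Le] without it.

Here we settle the *singular* case. We consider
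$$-\Delta_p^Hu:=-\operatorname{div}\big(H(\nabla u)^{p-1}\nabla H(\nabla u)\big)=u^{p^*-1},\qquad p^*=\frac{Np}{N-p}.\tag{$\mathcal E$}$$

**Assumptions.** The following hold in the whole paper.

- $(h_p)$: $N\ge2$ and $1<p<N$.
- $(h_H)$: $H$ is a norm on $\mathbb R^N$, of class $C^{2,\beta}_{\rm loc}$ away from the origin, and $D^2(H^2)$ is positive definite there.

We write $\|x\|=H_0(x)$ for the dual norm, $B_r(y)=\{\|x-y\|<r\}$ for the Wulff balls, $B_r=B_r(0)$, and $\alpha=(N-p)/p$.

**Definition 1.1.** A *solution* of $(\mathcal E)$ in an open set is a positive $C^1$ function that satisfies $(\mathcal E)$ weakly. A solution in a punctured neighbourhood of $0$ is *singular* if it is unbounded near $0$. A *Fowler profile* is a function $U$ such that $U(\|x\|)$ is a solution in $\mathbb R^N\setminus\{0\}$ and $r^\alpha U(r)$ is a constant or periodic function of $\log r$.

Bounded solutions extend across the origin [S1], so "singular" means that the singularity is not removable. Fowler profiles do not depend on $H$, and up to scaling they form a one-parameter family. Our main results are the following.

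**Theorem 1.2.** *Let $u$ be a singular solution of $(\mathcal E)$ in $\Omega\setminus\{0\}$, where either*

*(a) $\Omega=\mathbb R^N$, or*

*(b) $\Omega=B_R$, $u\in C^1(\overline{B_R}\setminus\{0\})$, and $u$ is a positive constant on $\partial B_R$.*

*Then $u(x)=U(\|x\|)$ for a Fowler profile $U$, and $x\cdot\nabla u<0$ in $\Omega\setminus\{0\}$.*

**Theorem 1.3.** *Let $u$ be a singular solution of $(\mathcal E)$ in $B_1\setminus\{0\}$. Then there are a Fowler profile $U$ and $\sigma>0$ such that*
$$u(x)=U(\|x\|)\big(1+O(\|x\|^\sigma)\big)\qquad\text{as }x\to0.$$

As far as we know, both theorems are new for every norm that does not come from a scalar product, already when $p=2$. Subtracting the boundary constant $c$ turns (b) into the anisotropic version of the Dirichlet problem of [BEMV], for one equation with a point singularity and nonlinearity $(c+t)^{p^*-1}$. We do not treat systems, first order terms or other powers.

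Singular solutions have infinite energy, so global integral identities do not apply to them. We use instead the minimum of $u$ over $B_\rho(x)$, as a function of $\rho$. It satisfies an ordinary differential inequality that involves the curvature of the level sets. Averaging over $x$ produces a scale-invariant quantity that is monotone in the level, and is constant only for Wulff symmetric solutions. The curvature estimate in this step is the one used by Montiel and Ros [MR] for the Heintze–Karcher inequality; see [HLMG] for anisotropic surfaces.

To apply the formula we need the bound $u\le C\|x\|^{-\alpha}$, which in [CGS] is itself obtained by reflections. We prove it by a Pohozaev analysis of necks, in the tradition of Schoen and Li [Li]. Two intermediate facts about regular solutions, Lemmas 2.3 and 2.7, are not new. They belong to [Le], which follows work of Zhang on the Euclidean case. We include short proofs to keep the paper self-contained.

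Section 2 contains the monotonicity formula and the a priori estimates. Theorems 1.2 and 1.3 are proved in Sections 3 and 4.

## 2. Notation and preliminary results

### 2.1. Standard tools

We put $f(t)=t^{p^*-1}$, $F(t)=t^{p^*}/p^*$, $\Psi(t)=\frac{p-1}{p}t^p$, $\mathbf a=H^{p-1}\nabla H$, $p'=\frac p{p-1}$ and $\gamma=\frac{N-p}{p-1}$. Then
$$\alpha p^*=N,\qquad \alpha(p^*-p)=p,\qquad \gamma-\alpha=\gamma/p,\qquad \gamma(p^*-1)=N+p'.$$
If $\|\xi\|=1$ and $n=\nabla H_0(\xi)$, duality gives $H(n)=n\cdot\xi=1$, $\nabla H(n)=\xi$ and
$$D^2H(n)n=0,\qquad D^2H_0(\xi)\xi=0,\qquad D^2H_0(\xi)D^2H(n)=I-n\otimes\xi.\tag{2.1}$$
On *radial* functions $\phi(\|x\|)$ the operator is $r^{1-N}(r^{N-1}|\phi'|^{p-2}\phi')'$. We call $G$ *harmonic* if $\Delta_p^HG=0$. The function $\Phi(x)=\|x\|^{-\gamma}$ is harmonic away from $0$.

**(T1) Regularity** [DB, T, GT]. Bounded solutions with bounded right-hand side satisfy interior $C^{1,\beta'}$ estimates. Where the gradient does not vanish, Schauder theory applies. So solutions of $(\mathcal E)$ are $C^2$ there, and $C^1$ convergence of solutions improves to $C^2$ convergence there.

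**(T2) Harnack inequality** [S1]. If $v\geq0$ solves $-\Delta^H_pv=qv^{p-1}$ in $B_{2r}(y)$ with $0\le q\le Mr^{-p}$, then $\sup_{B_r(y)}v\le C(M)\inf_{B_r(y)}v$.

**(T3) Comparison.** The weak comparison principle holds. Points have zero $p$-capacity, so a nonnegative supersolution may be singular at one point [HKM, Ch. 7]. In particular, let $v\ge0$ be a supersolution in $B_L(y)$ minus at most one point, with $v\ge t$ on $\partial B_r(y)$. Then
$$v\ge t\,r^\gamma\big(\Phi(\cdot-y)-L^{-\gamma}\big)\qquad\text{in }B_L(y)\setminus B_r(y).\tag{2.2}$$
The strong comparison principle holds in any connected open set where one of the two $C^1$ functions has no critical point. Indeed, near a contact point their difference satisfies a linear uniformly elliptic inequality.

**(T4) Flux and Pohozaev invariant.** For a solution in an annulus centred at $0$, let
$$\mathcal F(u,r)=-\int_{\partial B_r}\mathbf a(\nabla u)\cdot\nu\,dS,$$
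$$P(u)=\int_{\partial B_r}\Big[\Big(F(u)-\frac{H(\nabla u)^p}p\Big)x+(x\cdot\nabla u+\alpha u)\,\mathbf a(\nabla u)\Big]\cdot\nu\,dS.$$
The Pohozaev identity holds for $C^1$ weak solutions [DMS]. Hence $P(u)$ does not depend on $r$, and it vanishes if $u$ is a solution in the whole ball. For harmonic functions the same is true of $P_0$, defined by omitting $F$. For $a>0$ one computes
$$\mathcal F(a\Phi,r)=N|B_1|(a\gamma)^{p-1},\qquad P_0(a\Phi+b)=-\alpha b\,\mathcal F(a\Phi,r).\tag{2.3}$$

We use two scalings,
$$u_r(x)=r^\alpha u(rx),\qquad u^{[r]}(x)=r^\gamma u(rx)=r^{\gamma/p}u_r(x).$$
The first preserves $(\mathcal E)$ and $P$. The second preserves the flux. If $u_j$ are solutions, $t_j\to0$, and $u_j/t_j\to G$ in $C^1_{\rm loc}$ of an annulus, then
$$G\text{ is harmonic and }\ t_j^{-p}P(u_j)\to P_0(G).\tag{2.4}$$

### 2.2. Radial solutions

For a decreasing radial solution $U$, put $t=\log r$, $V=r^\alpha U$ and $Z=(r^{\alpha+1}|U'|)^{p-1}$. The equation becomes
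$$\dot V=\alpha V-Z^{1/(p-1)},\qquad \dot Z=V^{p^*-1}-\alpha Z.\tag{2.5}$$
This system is Hamiltonian, with first integral $\mathcal J=F(V)+Z^{p'}/p'-\alpha VZ$, and $P(U)=N|B_1|\mathcal J$.

In the open quadrant, $\mathcal J$ has exactly one critical point, a nondegenerate minimum. It is strictly convex in $Z$, with minimum $V^{p^*}/p^*-\alpha^pV^p/p$ attained where $\dot V=0$. Two facts follow from the phase portrait.

**(R1)** The complete orbits contained in a compact subset of the open quadrant are exactly the level sets with $\mathcal J<0$. Each is the equilibrium or a single periodic orbit. They correspond to the Fowler profiles.

**(R2)** For $\tau>0$, the solution $U_\tau$ with $U_\tau(\tau)=1$ and $U_\tau'(\tau)=0$ has $\mathcal J>0$. It decreases to zero at a finite radius, where its slope is nonzero. As $\tau\to0$, $U_\tau(\tau+\cdot)$ converges locally uniformly to the solution for $\tau=0$, which is the *bubble*
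$$\mathcal U(r)=(1+c_0r^{p'})^{-\alpha},\qquad c_0=\gamma^{-1}N^{-1/(p-1)}.$$
We also write $\mathcal U$ for $\mathcal U(\|x\|)$. At infinity $\mathcal U/\Phi\to a_0:=c_0^{-\alpha}$.

### 2.3. The method of inscribed balls

In this subsection $\Omega$ is $\mathbb R^N$ or $B_R$. The function $u$ is a solution in $\Omega\setminus\{0\}$, continuous up to $\partial\Omega$, with
$$C^{-1}\|x\|^{-\alpha}\le u(x)\le C\|x\|^{-\alpha}.\tag{2.6}$$
We set $u(0)=+\infty$ and $s_0=\max_{\partial\Omega}u$, with $s_0=0$ if $\Omega=\mathbb R^N$.

Let $g=H(\nabla u)$. At a *regular* point, that is one where $g>0$, let
$$n=-\nabla u/g,\qquad \xi=\nabla H(n),\qquad T=n^\perp.$$
Then $\nabla g=-D^2u\,\xi$, and $D\xi=-g^{-1}D^2H(n)D^2u$ has range in $T$. Let $\kappa_1\ge\dots\ge\kappa_{N-1}$ be the eigenvalues of $D\xi|_T$. By (2.1) they are the eigenvalues of the form $-g^{-1}D^2u|_T$ relative to the positive form $D^2H_0(\xi)|_T$. With $K=\sum\kappa_j=\operatorname{div}\xi$, the equation reads
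$$f(u)=g^{p-1}K-(p-1)g^{p-2}D^2u(\xi,\xi).\tag{2.7}$$

Let $\nabla_Tg$ be the orthogonal projection of $\nabla g$ on $T$. For $\rho>0$ put
$$\vartheta(y,\rho)=\frac{(p-1)|\nabla_Tg|^2}{g\,\big(|D^2u|+g|D^2H_0(\xi)|/\rho\big)}.$$
On the open set $\mathcal R^+$ of regular points with $K>0$, define the *defect*
$$\delta=\frac{N-1}N-\int_0^{1/\kappa_1}(K-\vartheta)^+\prod_j(1-\rho\kappa_j)\,d\rho.$$
Elsewhere put $\delta=(N-1)/N$.

On $\mathcal R^+$ the defect is a continuous function of $(\nabla u,D^2u)$, and it is invariant under scaling. By the arithmetic–geometric mean inequality, the integral is at most
$$K\int_0^{(N-1)/K}\Big(1-\frac{\rho K}{N-1}\Big)^{N-1}d\rho=\frac{N-1}{N}.$$
Hence $\delta\ge0$, and at points of $\mathcal R^+$
$$\delta=0\iff\kappa_1=\dots=\kappa_{N-1}\ \text{ and }\ \nabla_Tg=0.\tag{2.8}$$

For $x\neq0$ with $u(x)>s_0$, define
$$m_x(\rho)=\min_{\overline{B_\rho(x)}}u,\qquad g_x=-m_x',$$
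for those $\rho$ such that the closed ball lies in $\{u>s_0\}$. The function $m_x$ decreases from $u(x)$ to $s_0$. For $\theta\in C_c((s_0,\infty))$, put
$$\mathcal Q_u[\theta]=\iint\theta(m_x)\big(\Psi(g_x)+F(m_x)\big)g_x\,d\rho\,dx-\frac1{p^*}\int u\,\theta(u)g^p\,dx.$$
We call $\theta$ a *bump* if $\theta\ge0$ and $\int\theta=1$.

If $u=U(\|x\|)$ with $U'<0$, then $m_x(\rho)=U(\|x\|+\rho)$. Polar coordinates then give, for every bump,
$$\mathcal Q_u[\theta]=|B_1|\,\mathcal J=P(u)/N.\tag{2.9}$$

**Lemma 2.1 (monotonicity formula).** *Let $\theta_1,\theta_2$ be bumps supported in $(s_0,s_1]$ and $[s_2,\infty)$ respectively, where $s_1<s_2$. Then*
$$\int_{\{s_1<u<s_2\}}\delta\,g^p\,dx\le\mathcal Q_u[\theta_1]-\mathcal Q_u[\theta_2].$$

*Proof.* Let $\eta\in C_c^1((s_0,\infty))$ be the primitive of $\theta_1-\theta_2$. Then $\eta\geq0$, and $\eta=1$ on $[s_1,s_2]$.

*Step 1: contact points.* Call $y\in\overline{B_\rho(x)}$ a *contact point* if $u(y)=m_x(\rho)$. Clearly $y\ne0$. Choose a small ball $B_r(x')\subset B_\rho(x)$ that has $y$ on its boundary and whose closure misses $0$. For small $\varepsilon$, the function $\phi=\varepsilon(r^{p'}-\|\cdot-x'\|^{p'})$ satisfies
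$$-\Delta_p^H\phi=N(\varepsilon p')^{p-1}\le f(u)\quad\text{in }B_r(x').$$
So $u-u(y)\ge\phi$ there, and $y$ is a regular point. It follows that $\|y-x\|=\rho$ and $y=x+\rho\,\xi(y)$.

As $\rho$ ranges over a compact interval, the contact points form a compact set of regular points. Therefore, for $\rho'$ near $\rho$,
$$m_x(\rho')\le u\big(x+\rho'\xi(y)\big)\le m_x(\rho)-g(y)(\rho'-\rho)+C(\rho'-\rho)^2.$$
Thus $m_x$ is locally semiconcave. Where it is differentiable, $g_x(\rho)=g(y)$ for every contact point $y$. Consequently $g_x(0+)=g(x)$, and the derivative of $\Psi(g_x)$ is a measure with nonnegative singular part.

*Step 2: a differential inequality.* For a.e. $\rho$, the function $m_x$ has a second order expansion at $\rho$. We have $u\ge m_x(\|\cdot-x\|)$, with equality at a contact point $y$. Hence at $y$
$$S:=D^2u-m_x''\,n\otimes n+\frac g\rho D^2H_0(\xi)\ge0.$$
Restricting to $T$ gives $\rho\kappa_1\le1$. For $e=\nabla_Tg$ we have
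$$S(\xi,e)=-|e|^2,\qquad S(e,e)\le\big(|D^2u|+g|D^2H_0(\xi)|/\rho\big)|e|^2.$$
The Cauchy–Schwarz inequality for $S$ then yields
$$D^2u(\xi,\xi)-m_x''=S(\xi,\xi)\ge\frac{g\,\vartheta}{p-1}.$$
Inserting this in (2.7) and multiplying by $g$, we obtain
$$f(m_x)g_x\le\big(\Psi(g_x)\big)'+g(y)^p\big(K(y)-\vartheta(y,\rho)\big)^+.\tag{2.10}$$

*Step 3: integration.* At regular points let $W(y,\rho)=\eta(u)g^p(K-\vartheta)^+$ if $\rho\kappa_1\le1$, and $W=0$ otherwise. Multiply (2.10) by $\eta(m_x)$ and integrate by parts in $\rho$. The singular part from Step 1 has the favourable sign, so
$$\eta(u)\big(\Psi(g)+F(u)\big)(x)\le\int\eta'(m_x)\big(\Psi(g_x)+F(m_x)\big)g_x\,d\rho+\int\sum_{y:\;y-\rho\xi(y)=x}W(y,\rho)\,d\rho.$$
We now integrate in $x$. The first two terms are bounded and have bounded support, because the relevant contact points lie in a compact subset of $\Omega\setminus\{0\}$.

The map $y\mapsto y-\rho\xi(y)$ is $C^1$ on the regular set, with Jacobian $\prod_j(1-\rho\kappa_j)$. By the area formula, the last term integrates to
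$$\int\eta(u)\Big(\frac{N-1}N-\delta\Big)g^p\,dy.$$
Since $\frac{N-1}N-\frac{p-1}p=\frac1{p^*}$, we arrive at
$$\int\eta(u)\,\delta g^p+\int\eta(u)\Big(F(u)-\frac{g^p}{p^*}\Big)\le\iint\eta'(m_x)\big(\Psi(g_x)+F(m_x)\big)g_x\,d\rho\,dx.$$
Testing $(\mathcal E)$ with $u\,\eta(u)$ shows that the second integral on the left equals $\frac1{p^*}\int u\,\eta'(u)g^p$. Hence $\int\eta(u)\,\delta g^p\le\mathcal Q_u[\eta']$. ∎

**Lemma 2.2.** *Assume that $\Omega=\mathbb R^N$ or that $u$ is constant on $\partial\Omega$. If $\delta=0$ on $\mathcal R^+$, then $u=U(\|x\|)$ with $U'<0$. If $\Omega=\mathbb R^N$, then $U$ is a Fowler profile.*

*Proof.* By (T3), $u\ge s_0$. The inequality is strict in $\Omega$, because Step 1 above excludes interior minima.

The quotient $(u-s_0)/(\|x\|^{-\gamma}+\|x\|^{-\alpha/2})$ attains its maximum at an interior point. There $u$ is touched from above by a strictly decreasing radial function, so $\kappa_j\ge1/\|x\|$ for all $j$. Hence $\mathcal R^+\ne\emptyset$. Let $A$ be one of its components.

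By (2.8), on $A$ we have $D\xi|_T=\kappa I$, and $g$ is locally a $C^1$ function of $u$. By (2.7), $\kappa$ is locally a function of $u$ as well. So $c=y-\xi/\kappa$ is constant on each small piece of level surface.

Moreover $D^2u\,\xi=-\nabla g$ is parallel to $n$, so $D\xi\,\xi=0$. The integral curves of $\xi$ are therefore straight lines, along which $\xi$ is constant. It follows that locally
$$\xi=\frac{y-c}{\|y-c\|},\qquad\kappa=\frac1{\|y-c\|},$$
and that $u$ is locally a function of $\|y-c\|$. In particular $c$ is constant on $A$, and every regular point of $\overline A$ belongs to $A$.

Consider a component of $A\cap\partial B_r(c)$. Both $u$ and $g$ are constant on it, so its closure avoids $0$, $\partial\Omega$ and the critical points. It is thus open and closed in the sphere. Hence $A=\{r_1<\|y-c\|<r_2\}$, and $u=U(\|y-c\|)$ in $A$ with $U'<0$.

By (2.6) and (T1), $\mathcal F(u,\varepsilon)=O(\varepsilon^\alpha)$, so the origin carries no flux. Therefore
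$$N|B_1|\,r^{N-1}|U'(r)|^{p-1}=\int_{B_r(c)}f(u)\,dx\qquad(r_1<r<r_2).$$
So $U'$ cannot tend to $0$ at a positive finite endpoint. A boundary sphere of $A$ can then contain no point of $\Omega\setminus\{0\}$. This forces $A=\Omega\setminus\{c\}$, and $c=0$ because $0\notin A$.

Finally, the last identity and (2.6) bound $V$ and $Z$ from above and below. If $\Omega=\mathbb R^N$, (R1) applies. ∎

### 2.4. A priori estimates

Our goal is now to prove (2.6). The proof of the first lemma compares gradients with model solutions, an idea that goes back to [Kr, CGSe].

**Lemma 2.3.** *If $u$ is a solution in $\mathbb R^N$ with $u\le u(0)=1$, then $u=\mathcal U$.*

*Proof.* Fix $\tau>0$. For $\lambda>1$ let $U^\lambda(r)=\lambda U_\tau(\lambda^{1/\alpha}r)$, and define $\Gamma_\lambda$ by $|(U^\lambda)'|=\Gamma_\lambda(U^\lambda)$. By (R2), $\Gamma_\lambda$ is positive on $[0,1]$, depends continuously on $\lambda$, and tends to $+\infty$ uniformly as $\lambda\to\infty$. The gradient of $u$ is bounded by (T1). Hence
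$$\phi(\lambda)=\sup_{\mathbb R^N}\big(H(\nabla u)-\Gamma_\lambda(u)\big)$$
is continuous, and negative for large $\lambda$.

Suppose that $\phi(\lambda)=0$ for some $\lambda>1$. A limit of translates of $u$ gives a function $v$, with $0\le v\le1$, for which the supremum is attained. It is not constant, so it is a positive solution by (T2).

Put $d=(U^\lambda)^{-1}(v)$ and $h=H(\nabla d)$. Then $h\le1$, with equality somewhere. Near a point where $h=1$, let $\xi=\nabla H(\nabla d)$ and $X=h^{p-1}\xi$. The equations for $v$ and $U^\lambda$ give
$$\operatorname{div}X=\frac{N-1}d+b(d)(1-h^p)$$
with $b$ smooth. Since $X$ and $\operatorname{div}X$ are $C^1$, we have in the sense of distributions
$$\operatorname{div}(DX\,X)=\operatorname{tr}\big((DX)^2\big)+X\cdot\nabla\operatorname{div}X,\qquad DX\,X=D\mathbf a(\nabla d)\,\nabla(h^p/p).$$
Up to errors $O(|1-h|+|\nabla h|)$,
$$DX=D\xi,\qquad\operatorname{div}\xi=\frac{N-1}d,\qquad X\cdot\nabla\operatorname{div}X=-\frac{N-1}{d^2}.$$
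The matrix $D\xi$ has real eigenvalues, one of which is zero. So $\operatorname{tr}((D\xi)^2)\ge(\operatorname{div}\xi)^2/(N-1)$.

Thus $z=1-h^p\ge0$ satisfies $\operatorname{div}(D\mathbf a(\nabla d)\nabla z)\le C(z+|\nabla z|)$. By the strong maximum principle the set $\{h=1\}$ is open, so $h\equiv1$. This is impossible, because $d$ is bounded.

Hence $\phi<0$ on $(1,\infty)$, and $(U^\lambda)^{-1}(u)$ is $1$-Lipschitz for $\|\cdot\|$. Letting $\lambda\to1$ and then $\tau\to0$, we obtain $u\ge\mathcal U$.

If $u\not\equiv\mathcal U$, then $u>\mathcal U$ away from $0$ by (T3). So $u\ge\mathcal U+\varepsilon$ on $\partial B_1$, and hence in $B_1$. This is false at the origin. ∎

The next lemma is in the spirit of [KV].

**Lemma 2.4.** *Let $G$ be harmonic in $B_R\setminus\{0\}$, with $0\le G\le C\Phi$ near $0$.*

*(i) The quotient $G/\Phi$ has a limit $a$ at $0$, and $G$ has the same flux as $a\Phi$.*

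*(ii) If $a>0$, $G\ge a\Phi$ and $P_0(G)=0$, then $G=a\Phi$.*

*Proof.* (i) Let $a^\pm$ be the upper and lower limits. For suitable $r_k\to0$, the functions $G^{[r_k]}$ converge to a harmonic function that touches $a^+\Phi$ from one side. By (T2) and (T3) the limit equals $a^+\Phi$. So $G$ has the flux of $a^+\Phi$. The same holds for $a^-$, and (2.3) gives $a^+=a^-$.

(ii) If $w=G-a\Phi$ is not identically zero, it is positive by (T3). Compare $G$ with $(a\pm\varepsilon)\Phi$ plus constants, and let $\varepsilon\to0$. This shows that near $0$ the function $w$ lies between two positive constants.

Let $b=\limsup_{x\to0}w>0$ be approached on the spheres $\partial B_{r_k}$, and put $w_k=w(r_k\cdot)$. We have
$$G^{[r_k]}=a\Phi+r_k^\gamma w_k\to a\Phi.$$
So the $w_k$ solve linear divergence form equations whose coefficients are locally uniformly elliptic and Hölder continuous. A subsequence converges in $C^1_{\rm loc}(\mathbb R^N\setminus\{0\})$. The limit attains its maximum $b$, so it is constant. By (2.3),
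$$0=P_0(G^{[r_k]})=P_0(a\Phi+r_k^\gamma b)+o(r_k^\gamma)=-c\,r_k^\gamma b+o(r_k^\gamma)$$
with $c>0$. This is a contradiction. ∎

**Lemma 2.5.** *Let $D\subset\mathbb R^N\setminus\{0\}$ be open and connected, let $a>0$, and let $r_j\to\infty$. Let $u_j\le M$ be solutions in $r_jD$. Assume that $\liminf u_j^{[r_j]}\ge a\Phi$ in $D$, and that $u_j^{[r_j]}\to a\Phi$ at one point. Then $u_j^{[r_j]}\to a\Phi$ in $C^1_{\rm loc}(D)$.*

*Proof.* We claim that there are $\varepsilon_0$ and $C$, depending on $M$, with the following property. If $u\le M$ is a solution in $B_{7r}(y)$ and $u(y)\le\varepsilon_0r^{-\gamma}$, then $u\le Cu(y)$ in $B_r(y)$.

Let $y'$ maximize $(3r-\|x-y\|)\,u(x)^{1/\alpha}$ in $\overline{B_{3r}(y)}$. If the maximum is at most $4$, the claim follows from (T2).

Otherwise put $\ell=u(y')^{-1/\alpha}<3r/4$. Then $u\le2^\alpha u(y')$ in $B_{2\ell}(y')$, so $u\ge cu(y')$ in $B_\ell(y')$ by (T2). Now (2.2) in $B_{4r}(y')$ gives
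$$u(y)\ge c\,u(y')\,\ell^\gamma r^{-\gamma}=c\,u(y')^{-1/(p-1)}r^{-\gamma}\ge c\,M^{-1/(p-1)}r^{-\gamma}.$$
This is excluded when $\varepsilon_0$ is small, and the claim follows.

Suppose that $u_j^{[r_j]}\to a\Phi$ at some $y\in D$. By the claim, the sequence is bounded in a ball around $y$, whose radius is locally uniform in $y$. Every limit in this ball is harmonic and touches $a\Phi$ from above, so it equals $a\Phi$. The set of such points $y$ is therefore open and closed in $D$. ∎

**Lemma 2.6.** *Let $R_j\to\infty$, $R_j\le\rho_j$ and $a>0$. Let $u_j\le M$ be solutions in $\{R_j/2<\|x\|<2\rho_j\}$ with $P(u_j)=0$. Assume that $u_j\ge(a-o(1))\Phi$ in this annulus, and that $u_j/\Phi\to a$ uniformly on $\partial B_{R_j}$. Then $u_j/\Phi\to a$ uniformly in $\{R_j\le\|x\|\le\rho_j\}$.*

*Proof.* Otherwise there is $\varepsilon>0$ such that, along a subsequence, $\max_{\partial B_r}u_j/\Phi$ reaches $a+\varepsilon$ at a first radius $r_j\in(R_j,\rho_j]$. Lemma 2.5, applied at scale $R_j$, shows that $r_j/R_j\to\infty$. It also shows that $\mathcal F(u_j,R_j)$ tends to the flux of $a\Phi$.

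Along a subsequence, $u_j^{[r_j]}\to G$ in $C^1_{\rm loc}(B_1\setminus\{0\})$, with $a\Phi\le G\le(a+\varepsilon)\Phi$. By (2.4), $G$ is harmonic and $P_0(G)=0$. Moreover
$$\int_{B_{r_j}\setminus B_{R_j}}f(u_j)\,dx\le C\int_{R_j}^\infty r^{-1-p'}dr\to0,$$
so $G$ has the flux of $a\Phi$. Lemma 2.4 gives $G=a\Phi$. By Lemma 2.5 the convergence extends across $\partial B_1$, which contradicts the choice of $r_j$. ∎

We will apply Lemma 2.6 in the following situation. Let $v_j$ be solutions in $B_{L_j}$ minus at most one point, where $L_j\to\infty$, and let $v_j\to\mathcal U$ locally uniformly. If $R_j\to\infty$ slowly enough, then $v_j/\Phi\to a_0$ uniformly in $\{R_j/2\le\|x\|\le R_j\}$. By (2.2),
$$v_j\ge(a_0-o(1))\big(\Phi-L_j^{-\gamma}\big)\qquad\text{for }R_j/2\le\|x\|<L_j.\tag{2.11}$$

**Lemma 2.7.** *If $u$ is a solution near $\overline{B_r(y)}$, then $u(y)\big(\min_{\overline{B_r(y)}}u\big)^{p-1}\le Cr^{p-N}$, where $C=C(N,p,H)$.*

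*Proof.* Take $r=1$ and $y=0$. Suppose that $u_j(0)\,\iota_j^{p-1}\to\infty$, where $\iota_j=\min_{\overline{B_1}}u_j$. Let $x_j$ maximize $(1-\|x\|)^pu_j(x)^{1/\alpha}$, and put
$$\Lambda_j=u_j(x_j)^{1/\alpha},\qquad L_j=\tfrac12(1-\|x_j\|)\Lambda_j,\qquad v_j(x)=\frac{u_j(x_j+x/\Lambda_j)}{u_j(x_j)}.$$
Then $v_j(0)=1$ and $v_j\le(1-\|x\|/2L_j)^{-p\alpha}$ in $B_{L_j}$. Also
$$L_j^\gamma\inf_{B_{L_j}}v_j\ge2^{-\gamma}\big((1-\|x_j\|)^p\Lambda_j\big)^{\gamma/p}\iota_j\ge2^{-\gamma}u_j(0)^{1/(p-1)}\iota_j\to\infty.$$
In particular $L_j\to\infty$, and $v_j\to\mathcal U$ by Lemma 2.3.

Choose $\rho_j=o(L_j)$ such that $\rho_j^\gamma\inf_{B_{L_j}}v_j\to\infty$. Since $P(v_j)=0$, Lemma 2.6 and (2.11) give $\rho_j^\gamma v_j\to a_0$ on $\partial B_{\rho_j}$. This is a contradiction. ∎

**Proposition 2.8.** *(i) Every solution in $B_1\setminus\{0\}$ satisfies $u\le C\|x\|^{-\alpha}$ near $0$.*

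*(ii) Every solution in $\mathbb R^N\setminus\{0\}$ with $P(u)\ne0$ satisfies the same bound near infinity.*

*Proof.* Suppose that $\|y_j\|^\alpha u(y_j)\to\infty$, where $y_j\to0$ in case (i) and $\|y_j\|\to\infty$ in case (ii). Let $x_j$ maximize $(\|y_j\|/2-\|x-y_j\|)\,u(x)^{1/\alpha}$ in the closed ball of centre $y_j$ and radius $\|y_j\|/2$. Put
$$\Lambda_j=u(x_j)^{1/\alpha},\qquad v_j(x)=\frac{u(x_j+x/\Lambda_j)}{u(x_j)},\qquad z_j=-\Lambda_jx_j,\qquad d_j=\|z_j\|.$$
As in Lemma 2.7, $v_j\to\mathcal U$. The function $v_j$ is a solution in $B_{L_j}\setminus\{z_j\}$, with $L_j=\Lambda_j/2$ in case (i) and $L_j=\infty$ in case (ii). In both cases $d_j\to\infty$ and $d_j=o(L_j)$.

*Step 1: a uniform bound.* By (2.2), $v_j\ge c\Phi$ for $1\le\|x\|\le L_j/2$. If $x\notin B_{d_j/2}(z_j)$, then $\|x-z_j\|\ge\|x\|/3$. Applying Lemma 2.7 in $B_{\|x\|/4}(x)$ for $\|x\|\geq2$, we get
$$v_j\le M\qquad\text{in }B_{L_j/4}\setminus B_{d_j/2}(z_j).$$

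*Step 2: $P(u)=0$.* The function $v_j$ has no singularity in $B_{d_j/2}$, so its Pohozaev invariant there is zero. Lemma 2.6 gives $v_j/\Phi\to a_0$ on $\partial B_{d_j/4}$.

We may assume that $z_j/d_j\to z$. By (2.11) and Lemma 2.5,
$$v_j^{[d_j]}\to a_0\Phi\qquad\text{in }C^1_{\rm loc}\Big(\mathbb R^N\setminus\big(\{0\}\cup\overline{B_{2/3}(z)}\big)\Big).\tag{2.12}$$
Now $w_j:=v_j(\cdot+z_j)$ equals $u_{1/\Lambda_j}$, so $P(w_j)=P(u)$. Computing this number on $\partial B_{3d_j}$ by means of (2.12) gives $|P(u)|\le Cd_j^{-\gamma}\to0$. This proves (ii).

*Step 3: conclusion in case (i).* Since $\gamma>\alpha$, we can choose $\rho_j$ with
$$\rho_j/d_j\to\infty,\qquad\rho_j=o(\Lambda_j),\qquad\rho_j^\gamma\Lambda_j^{-\alpha}\to\infty.$$
By (2.12) there are $R_j\le\rho_j$, with $R_j/d_j\to\infty$, such that $w_j/\Phi\to a_0$ uniformly on $\partial B_{R_j}$. By (2.11) and Steps 1 and 2, Lemma 2.6 applies to $w_j$. So $\rho_j^\gamma w_j$ is bounded on $\partial B_{\rho_j}$.

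On the other hand $u\ge c>0$ near $0$ by (T3). Hence $w_j\ge c\Lambda_j^{-\alpha}$ on $\partial B_{\rho_j}$, which is a contradiction. ∎

Put $\chi(r)=r^\alpha\min_{\partial B_r}u$. Where the upper bound holds, (T1) and (T2) give the Harnack inequality on dyadic annuli and the estimate $|\nabla u|\le Cu/\|x\|$. Consequently
$$|P(u)|\le C\chi(r)^p.\tag{2.13}$$

**Proposition 2.9.** *Every singular solution satisfies $u\ge c\|x\|^{-\alpha}$ near $0$.*

*Proof.* Suppose that $\liminf_{r\to0}\chi=0$. Then $P(u)=0$ by (2.13).

*Case 1: $\limsup_{r\to0}\chi>0$.* There are intervals $[r_j^-,r_j^+]$ tending to $0$, at whose endpoints $\chi\ge\varepsilon$, and on which the minimum $\chi(r_j)$ tends to $0$. By the Harnack inequality, $r_j^-/r_j\to0$ and $r_j^+/r_j\to\infty$.

Along a subsequence $u_{r_j}/\chi(r_j)\to G$. By (2.4), $G$ is harmonic in $\mathbb R^N\setminus\{0\}$ and $P_0(G)=0$. Moreover $G\ge\|x\|^{-\alpha}$.

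By (2.2), $G\ge r^\gamma(\min_{\partial B_r}G)\,\Phi$ outside $B_r$. Together with (T2), this gives $G\le C\Phi$ near $0$. It also gives $G\ge a\Phi$, where $a$ is the limit in Lemma 2.4.

If $a=0$, comparison with $\varepsilon\Phi+C$ would make $G$ bounded near $0$. So $a>0$, and $G=a\Phi$ by Lemma 2.4. This contradicts $G\ge\|x\|^{-\alpha}$ at infinity.

*Case 2: $\chi\to0$.* For $0<s<\gamma$ and $r=\|x\|$,
$$-(p-1)(r^{-s})''-\tfrac{N-1}r(r^{-s})'=(p-1)s(\gamma-s)r^{-s-2}.$$
Fix $0<s<\min\{\alpha,1/(p^*-1)\}$. Then $\phi=r^{-s}+\varepsilon r^{-\alpha}$ satisfies $-\Delta_p^H\phi\ge c\,r^{-p}\phi^{p-1}$, with $c$ independent of $\varepsilon$.

In a small ball $B_{r_0}$ we have $u^{p^*-p}<cr^{-p}$. The quotient $u/\phi$ tends to $0$ at the origin. It has no interior maximum: such a point would be regular, and the two differential relations would be incompatible there. Letting $\varepsilon\to0$, we get $u\le Cr^{-s}$, and so $f(u)\le C/r$.

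Finally, let $\psi=C'(r_0-r)+\varepsilon r^{-\alpha}+\max_{\partial B_{r_0}}u$. It satisfies $-\Delta_p^H\psi\ge c\,(C')^{p-1}/r$, so $u\le\psi$ for large $C'$. Letting $\varepsilon\to0$ shows that $u$ is bounded, which is a contradiction. ∎

## 3. Proof of Theorem 1.2

**Step 1: limits at the origin.** Let $u$ be any singular solution. By Propositions 2.8 and 2.9, the bounds (2.6) hold in a small ball. Fix a bump $\theta$ supported in $(1,2)$, and for small $r$ put
$$Q(r)=\mathcal Q_{u_r}[\theta]=\mathcal Q_u\big[r^\alpha\theta(r^\alpha\,\cdot)\big].$$
The functions $u_r$ satisfy (2.6) with the same constant. So the sets $\{u_r\ge1\}$ lie in a fixed ball. The sets $\{1\le u_r\le2\}$ lie in a fixed compact annulus, where $\nabla u_r$ is bounded. Hence $Q$ is bounded as $r\to0$, and Lemma 2.1 gives
$$\int_{\{u>s\}}\delta g^p\,dx<\infty\qquad\text{for large }s.\tag{3.1}$$

Let $r_k\to0$. Along a subsequence, $u_{r_k}\to v$ in $C^1_{\rm loc}(\mathbb R^N\setminus\{0\})$, where $v$ is a solution that satisfies (2.6) and $P(v)=P(u)$.

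The measure $\delta g^p\,dx$ is scale invariant. By (3.1), its mass for $u_{r_k}$ on any compact annulus tends to zero. The convergence is $C^2$ near the regular points of $v$, so the defect of $v$ vanishes on its set $\mathcal R^+$. By Lemma 2.2, $v$ is a Fowler solution. In particular $P(u)<0$.

Contact points of $u_{r_k}$ converge to contact points of $v$. So the functions $m_x$ and $g_x$ converge almost everywhere. By dominated convergence and (2.9), $Q(r_k)\to P(u)/N$. Since the sequence was arbitrary,
$$\lim_{r\to0}Q(r)=P(u)/N.\tag{3.2}$$

**Step 2: case (a).** We know that $P(u)\ne0$. Proposition 2.8(ii) and (2.13) then give (2.6) in all of $\mathbb R^N\setminus\{0\}$.

The argument of Step 1 now applies as $r\to\infty$, and shows that $Q(r)\to P(u)/N$ there too. The two limits agree, so Lemma 2.1 gives $\int_{\mathbb R^N}\delta g^p=0$. Lemma 2.2 concludes the proof in this case.

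**Step 3: case (b).** Now (2.6) holds in $B_R\setminus\{0\}$, and $u>s_0$ there. Let $\theta_k$ be bumps supported in $(s_0,s_0+1/k)$.

For $x\neq0$, the contact points tend to $Rx/\|x\|$ as $m_x(\rho)\downarrow s_0$, because $\|\cdot\|$ is strictly convex. So the double integral in $\mathcal Q_u[\theta_k]$ tends to
$$\int_{B_R}\Big[\Psi\big(g(Rx/\|x\|)\big)+F(s_0)\Big]dx=\frac1N\int_{\partial B_R}\big(\Psi(g)+F(s_0)\big)\,x\cdot\nu\,dS.$$
Testing the equation with $\int_u^\infty\theta_k$ gives $\int\theta_k(u)g^p\to\mathcal F(u,R)$. On $\partial B_R$ the gradient is normal, so
$$P(u)=\int_{\partial B_R}\big(\Psi(g)+F(s_0)\big)\,x\cdot\nu\,dS-\alpha s_0\mathcal F(u,R).$$
Since $\alpha/N=1/p^*$, we conclude that $\mathcal Q_u[\theta_k]\to P(u)/N$.

By (3.2) and Lemma 2.1, $\delta g^p=0$ almost everywhere. By Lemma 2.2, $u$ is radial with negative radial derivative. Its profile has $\mathcal J<0$, so by (R1) it is the restriction of a Fowler profile. ∎

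## 4. Proof of Theorem 1.3

We use Hilbert's infinitesimal form of the Brunn–Minkowski inequality. Let $d\mu=x\cdot\nu\,dS$ on $\partial B_1$. If $Y\in H^1(\partial B_1)$ and $\int Y\,d\mu=0$, then
$$\int_{\partial B_1}D^2H(\nabla H_0)(\nabla Y,\nabla Y)\,d\mu\ge(N-1)\int_{\partial B_1}Y^2\,d\mu.\tag{4.1}$$
See [KM, Section 5], where the inequality is written on the unit sphere through the Gauss map.

**Step 1: the linearized equation.** Let $U$ be a Fowler profile, and let $w\in C^1(\mathbb R^N\setminus\{0\})$ solve
$$-\operatorname{div}\big(D\mathbf a(\nabla U)\nabla w\big)=f'(U)w,\qquad\operatorname*{osc}_{\partial B_r}w\le Cr^{-\alpha}.$$
We claim that $w$ is radial. With $\omega=x/\|x\|$, we have
$$D\mathbf a(\nabla U)=|U'|^{p-2}\big((p-1)\,\omega\otimes\omega+D^2H(\nabla H_0)\big).$$
Let $Y$ be a nonconstant eigenfunction of the quadratic form in (4.1), with eigenvalue $\lambda\ge N-1$. Then $\phi(r)=\int w(r\omega)Y(\omega)\,d\mu$ is $O(r^{-\alpha})$ and solves
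$$-(p-1)\big(r^{N-1}|U'|^{p-2}\phi'\big)'+\lambda r^{N-3}|U'|^{p-2}\phi=r^{N-1}f'(U)\phi.$$
The function $U'$ solves the same equation with $N-1$ in place of $\lambda$. Hence $\psi=\phi/U'$ satisfies
$$(p-1)\big(r^{N-1}|U'|^p\psi'\big)'=(\lambda-N+1)\,r^{N-3}|U'|^p\psi.$$
Here $|\psi|\le Cr$, and $r^{N-1}|U'|^p$ is comparable to $1/r$.

If $\psi\not\equiv0$, then $\psi\psi'>0$ at some point, because $\psi(0+)=0$. From that point on, $r^{N-1}|U'|^p|\psi'|$ is nondecreasing. So $|\psi|\ge cr^2$ for large $r$, which is impossible. The claim follows.

**Step 2: decay of the distance to the Fowler family.** Let $\mathcal O$ be the orbit of (2.5) on which $N|B_1|\mathcal J=P(u)$. Let $\mathcal N$ be a small compact invariant neighbourhood of $\mathcal O$, and let $\varphi_t$ be the flow. For $\zeta\in\mathcal N$, let $U_\zeta$ be the Fowler solution with $(V,Z)=\zeta$ at $r=1$.

The map $\zeta\mapsto U_\zeta$ is an injective immersion into the continuous functions on any annulus, so it is bi-Lipschitz on $\mathcal N$. Define
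$$e(r)=\min_{\zeta\in\mathcal N}\ \max_{1/4\le\|x\|\le4}|u_r-U_\zeta|,$$
and let $\zeta(r)$ be a minimizer. By Step 1 of Section 3, $e(r)\to0$ and $\zeta(r)$ approaches $\mathcal O$ as $r\to0$. Comparing on overlapping annuli, we get
$$\big|\zeta(r')-\varphi_{\log(r'/r)}\zeta(r)\big|\le C\big(e(r)+e(r')\big)\qquad\text{for }\tfrac12\le r'/r\le2.\tag{4.2}$$

We claim that, for some $L>1$ and all small $r$,
$$e(r)\le\tfrac12\sup_{r/L\le r'\le Lr}e(r').\tag{4.3}$$
Otherwise there are $L_k\to\infty$ and $r_k$, with $L_kr_k\to0$, such that $e<2e_k$ on $[r_k/L_k,L_kr_k]$, where $e_k=e(r_k)$. Put
$$w_k=\frac{u_{r_k}-U_{\zeta(r_k)}}{e_k}.$$
By (4.2), the functions $w_k$ are locally bounded. Their oscillation on $\partial B_r$ is at most $4r^{-\alpha}$ for $1/L_k\le r\le L_k$.

Along a subsequence, $\zeta(r_k)\to\zeta_\infty\in\mathcal O$. By Schauder estimates, $w_k$ converges in $C^1_{\rm loc}$ to a solution $w$ of the equation linearized at $U_{\zeta_\infty}$. By Step 1, $w$ is radial. So $w$ is the derivative of $U_\zeta$ at $\zeta_\infty$ in some direction $\zeta'$. Then
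$$u_{r_k}-U_{\zeta(r_k)+e_k\zeta'}=o(e_k)\qquad\text{on }\{1/4\le\|x\|\le4\}.$$
This contradicts the definition of $e_k$, and (4.3) is proved.

By (4.3), the function $\bar e(r)=\sup_{r'\le r}e(r')$ satisfies $\bar e(r/L)\le\bar e(r)/2$. Hence $e(r)\le Cr^{2\sigma}$ for some $\sigma>0$.

**Step 3: conclusion.** Put $\zeta_k=\zeta(2^{-k})$. By (4.2),
$$|\zeta_{k+1}-\varphi_{-\log2}\zeta_k|\le C4^{-k\sigma}.$$
Therefore $|\mathcal J(\zeta_k)-\mathcal J(\mathcal O)|\le C4^{-k\sigma}$.

If $\mathcal O$ is the equilibrium, it is a nondegenerate minimum of $\mathcal J$. So its distance from $\zeta_k$ is at most $C2^{-k\sigma}$.

Otherwise there are smooth coordinates $(\mathcal J,\Theta)$ near $\mathcal O$ in which the flow is $\Theta\mapsto\Theta+t\,\varpi(\mathcal J)$, with $\varpi$ smooth. The sequence $\Theta(\zeta_k)+k\,\varpi(\mathcal J(\mathcal O))\log2$ then has increments $O(4^{-k\sigma})$ modulo $2\pi$, so it converges at this rate.

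In both cases there is $\zeta\in\mathcal O$ with $|\zeta_k-\varphi_{-k\log2}\,\zeta|\le C2^{-k\sigma}$. Scaling back gives $|u-U_\zeta|\le C\|x\|^{\sigma-\alpha}$ near $0$. Since $U_\zeta\ge c\|x\|^{-\alpha}$, the theorem follows. ∎

## References

[A] A. D. Alexandrov, *A characteristic property of spheres*, Ann. Mat. Pura Appl. 58 (1962).

[BEMV] S. Biagi, F. Esposito, L. Montoro, E. Vecchi, *Symmetry and monotonicity of singular solutions to $p$-Laplacian systems involving a first order term*, arXiv preprint (2022).

[BFK] M. Belloni, V. Ferone, B. Kawohl, *Isoperimetric inequalities, Wulff shape and related questions for strongly nonlinear elliptic operators*, Z. Angew. Math. Phys. 54 (2003).

[CFR] G. Ciraolo, A. Figalli, A. Roncoroni, *Symmetry results for critical anisotropic $p$-Laplacian equations in convex cones*, Geom. Funct. Anal. 30 (2020).

[CGS] L. Caffarelli, B. Gidas, J. Spruck, *Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth*, Comm. Pure Appl. Math. 42 (1989).

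[CGSe] L. Caffarelli, N. Garofalo, F. Segala, *A gradient bound for entire solutions of quasi-linear equations and its consequences*, Comm. Pure Appl. Math. 47 (1994).

[DB] E. DiBenedetto, *$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations*, Nonlinear Anal. 7 (1983).

[DMS] M. Degiovanni, A. Musesti, M. Squassina, *On the regularity of solutions in the Pucci–Serrin identity*, Calc. Var. Partial Differential Equations 18 (2003).

[DPV] S. Dipierro, G. Poggesi, E. Valdinoci, *Radial symmetry of solutions to anisotropic and weighted diffusion equations with discontinuous nonlinearities*, Calc. Var. Partial Differential Equations 61 (2022).

[EMSV] F. Esposito, L. Muglia, B. Sciunzi, D. Vuono, *Classification of singular solutions to the subcritical Lane–Emden equation in $\mathbb R^N\setminus\{0\}$*, arXiv:2607.05128.

[GNN] B. Gidas, W.-M. Ni, L. Nirenberg, *Symmetry and related properties via the maximum principle*, Comm. Math. Phys. 68 (1979).

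[GT] D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

[HKM] J. Heinonen, T. Kilpeläinen, O. Martio, *Nonlinear Potential Theory of Degenerate Elliptic Equations*, Oxford Univ. Press, 1993.

[HLMG] Y. He, H. Li, H. Ma, J. Ge, *Compact embedded hypersurfaces with constant higher order anisotropic mean curvatures*, Indiana Univ. Math. J. 58 (2009).

[KM] A. V. Kolesnikov, E. Milman, *Local $L^p$-Brunn–Minkowski inequalities for $p<1$*, Mem. Amer. Math. Soc. 277 (2022).

[KMPS] N. Korevaar, R. Mazzeo, F. Pacard, R. Schoen, *Refined asymptotics for constant scalar curvature metrics with isolated singularities*, Invent. Math. 135 (1999).

[Kr] P. Kröger, *On the spectral gap for compact manifolds*, J. Differential Geom. 36 (1992).

[KV] S. Kichenassamy, L. Véron, *Singular solutions of the $p$-Laplace equation*, Math. Ann. 275 (1986).

[L] P.-L. Lions, *Two geometrical properties of solutions of semilinear problems*, Applicable Anal. 12 (1981).

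[Le] P. Le, *Critical anisotropic $p$-Laplace equations without finite energy: classification and a Schoen-type Harnack inequality*, arXiv:2610.00337.

[Li] Y. Y. Li, *Prescribing scalar curvature on $S^n$ and related problems, I*, J. Differential Equations 120 (1995).

[MR] S. Montiel, A. Ros, *Compact hypersurfaces: the Alexandrov theorem for higher order mean curvatures*, in Differential Geometry, Longman, 1991.

[S1] J. Serrin, *Local behavior of solutions of quasi-linear equations*, Acta Math. 111 (1964).

[S2] J. Serrin, *A symmetry problem in potential theory*, Arch. Rational Mech. Anal. 43 (1971).

[Sc] B. Sciunzi, *On the moving plane method for singular solutions to semilinear elliptic equations*, J. Math. Pures Appl. 108 (2017).

[T] P. Tolksdorf, *Regularity for a more general class of quasilinear elliptic equations*, J. Differential Equations 51 (1984).

[Y] H. Yang, *Asymptotic behavior of solutions to the critical $p$-Laplace equation near isolated singularities*, arXiv:2611.09440.
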